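\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}
\usepackage[linesnumbered,boxed,noend]{algorithm2e}

\newtheorem{THEOREM}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Fn}{\F[x_1,\ldots,x_n]}
\newcommand{\BigO}{\mathcal{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eqdef}{\stackrel{\Delta}{=}}
\newcommand{\xb}{\bar{x}}
\newcommand{\zb}{\bar{z}}
\newcommand{\ab}{\bar{a}}
\newcommand{\bb}{\bar{b}}
\newcommand{\ub}{\bar{u}}
\newcommand{\vb}{\bar{v}}
\newcommand{\hyb}[3]{\langle #1,#2\rangle_{#3}}
\newcommand{\Tab}{\mathrm{Tab}}
\newcommand{\mb}{\mathfrak{m}_{\bar{b}}}
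\newcommand{\Qs}{\mathcal{Q}}

\begin{document}

\title{Reconstructing Arithmetic Read-$k$ Formulae}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An arithmetic formula is \emph{read-$k$} if no variable appears in it more than $k$ times.
We give a randomized algorithm that, given oracle access to an $n$-variate read-$k$ formula over any field, outputs an equivalent arithmetic circuit in time $2^{\BigO(k\log^2k)}\cdot n^{\BigO(\log k)}$. Nothing is assumed about depth, multilinearity or genericity. As far as we know, polynomial-time reconstruction was open even for a sum of two read-once formulae.

The algorithm comes from a general way of turning lower bound proofs into worst-case reconstruction algorithms. It also reconstructs every formula of size $s$ in time $2^{\tilde{\BigO}(\sqrt s)}$, every multilinear formula in time $2^{s^{o(1)}}$, and bounded-read determinants in polynomial time. In addition, we refute Volkovich's conjectured local characterization of read-$k$ formulae and prove a corrected form of it.
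\end{abstract}

\section{Introduction}
\label{sec:intro}

A read-$k$ formula is an arithmetic formula in which each variable labels at most $k$ leaves. Every formula is read-$k$ for some $k$, so these classes lead from read-once formulae all the way to general ones. The case $k=1$ is well understood. The polynomials computed by read-once formulae (ROPs for short) can be reconstructed from an oracle in polynomial time \cite{HH91,BHH95,SV14,MV18}, and Volkovich \cite{Vol14} characterized them by their restrictions to three variables.

Two problems about $k\geq2$ were left open in \cite{Vol14}. The first is to reconstruct multilinear read-$k$ formulae efficiently, or at least sums of read-once formulae. The second, proposed as a step towards the first, is a conjecture that multilinear read-$k$ formulae are characterized by their restrictions to a constant number of variables.

In this work we reconstruct all read-$k$ formulae, multilinear or not. We say that a class of polynomials \emph{can be reconstructed in time $T$} if there is a randomized algorithm that, given the parameters of the class and oracle access to any member $P$, runs in time $T$ and with probability at least $3/4$ outputs an arithmetic circuit computing $P$. The circuit need not belong to the class. Time counts field operations, and over a small field the oracle may be queried on an extension field. The following is our main theorem.

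\begin{THEOREM}
\label{THM:readk}
Let $k\geq2$ and let $\F$ be any field. Read-$k$ formulae in $n$ variables over $\F$ can be reconstructed, with non-adaptive queries, in time $2^{\BigO(k\log^2k)}\cdot n^{\BigO(\log k)}$.
\end{THEOREM}

The time is polynomial for constant $k$ and quasi-polynomial for polylogarithmic $k$. The dependence on $k$ is good enough to give a subexponential algorithm for unrestricted formulae.

\begin{THEOREM}
\label{THM:size}
Over any field, formulae of size $s$ in $n$ variables can be reconstructed in time $\poly(n)\cdot2^{\BigO(\sqrt s\,\log^{3/2}s)}$.
\end{THEOREM}

This is $2^{o(n)}$ whenever $s=o(n^2/\log^3n)$, which is essentially the range in which Kalorkoti's method \cite{Kal85} proves lower bounds.

We give three more applications. A \emph{read-$k$ determinant} is a polynomial $\det(A_0+\sum_ix_iA_i)$, where the $A_i$ are square matrices over $\F$ of any dimension and $A_1,\ldots,A_n$ have rank at most $k$. By \cite{Val79}, this covers algebraic branching programs in which each variable labels at most $k$ edges. The case $k=1$ was solved recently in \cite{ACG26}.

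\begin{THEOREM}
\label{THM:det}
Let $k\geq2$. Over any field, read-$k$ determinants in $n$ variables can be reconstructed in time $2^{\BigO(k^2\log^3k)}\cdot n^{\BigO(\log k)}$.
\end{THEOREM}

A formula is \emph{multilinear} if each of its gates computes a multilinear polynomial. The next result places no bound on the depth or on the number of reads.

\begin{THEOREM}
\label{THM:ml}
Over any field, multilinear formulae of size $s$ in $n$ variables can be reconstructed in time $\poly(n)\cdot2^{2^{\BigO(\sqrt{\log s})}}$.
\end{THEOREM}

Theorem \ref{THM:ml} reflects a general principle: for multilinear polynomials, every algebraic natural proof \cite{FSV18,GKSS17} yields a reconstruction algorithm.

\begin{THEOREM}
\label{THM:natural}
Let $\F$ have characteristic $0$. Let $\mathcal C$ be a class of multilinear polynomials that is closed under renaming variables and under the substitutions $x_i\mapsto\alpha x_i+\beta$ for $\alpha,\beta\in\F$. Suppose we are given a circuit of size $\sigma$ for a non-zero polynomial of degree $D$ in $2^m$ variables that vanishes on the coefficient vector of every $m$-variate member of $\mathcal C$. Then the $n$-variate members of $\mathcal C$ can be reconstructed in time $\poly(n^m,\sigma,D)$.
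\end{THEOREM}

For example, suppose that a natural proof with $\sigma,D=2^{\BigO(m)}$ shows that some $m$-variate multilinear polynomial requires circuits of size $2^{m^{\Omega(1)}}$. Given this proof, one could reconstruct all multilinear polynomials with polynomial-size circuits in quasi-polynomial time.

Next, we settle the conjecture of \cite{Vol14}. It asserts that for some function $\ell oc(k)$, a polynomial has a multilinear read-$k$ formula iff all of its $\ell oc(k)$-variate restrictions at a typical assignment do. This fails for every $k\geq2$. However, the local condition does force a small \emph{circuit}.

\begin{THEOREM}
\label{THM:local}
The following hold over any field.
\begin{enumerate}
\item For every $k\geq2$ there is $m=\BigO(\log k)$ with the following property. If $n\geq m$ and all the $m$-variate restrictions of $P\in\Fn$ at a typical assignment have read-$k$ formulae, then $P$ has a circuit of size $2^{\BigO(k\log^2k)}\cdot n^{\BigO(\log k)}$.
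\item For every fixed $\ell\geq3$ and all large $n$ there is a multilinear $P\in\Fn$ such that every $\ell$-variate restriction of $P$, at every assignment, is a sum of two ROPs, but every formula for $P$ reads some variable $\Omega(n^{1/\ell}/\log n)$ times.
\end{enumerate}
\end{THEOREM}

Finally, we show that for sums of read-once formulae some freedom in the form of the output is necessary.

\begin{THEOREM}
\label{THM:hard}
For every $k\geq3$, it is $\mathsf{NP}$-hard to decide whether a given multilinear read-twice formula over $\mathbb Q$ computes a sum of $k$ ROPs. Hence, unless $\mathsf{NP}\subseteq\mathsf{BPP}$, no randomized polynomial-time algorithm reconstructs every sum of $k$ ROPs as a sum of $k$ read-once formulae.
\end{THEOREM}

\subsection{Techniques}

Algorithms for read-once formulae recover the gates of the formula. For $k\geq2$ the formula is far from unique and its parts may cancel, so we make no attempt to find it. Instead, we find a recurrence that $P$ satisfies.

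Fix a set $S$ of $m$ variables. Give each variable in $S$ two possible values and give every other variable a single value. This defines a cube of $2^m$ points. If $P$ is read-$k$, then its values on the cube depend on only $\BigO(km)$ parameters, whatever $n$ is. So already for some $m=\BigO(\log k)$ they satisfy a fixed polynomial equation, which we call a \emph{cube equation}.

A hybrid argument lets us solve such an equation for one vertex of the cube. We have no control over which vertex this is. The key observation is that it does not matter, because the two values of a variable play symmetric roles. We may therefore place the vertex at $\xb$ and take the second values from a random assignment $\ab$. The equation then expresses $P$ through the polynomials obtained by fixing non-empty subsets of $S$ to $\ab$.

Applied naively, this recurrence visits exponentially many restrictions. If $S$ is always chosen as the last $m$ live variables, it visits only restrictions whose live variables are a prefix together with fewer than $m$ others. There are $n^{\BigO(m)}$ of those, and dynamic programming gives the circuit. The model is used only to obtain the equation. Other equations give the other applications.

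\subsection{Related Work}

For $k\geq2$, research on read-$k$ formulae has concentrated on identity testing: for sums of ROPs \cite{SV15}, for multilinear read-$k$ formulae \cite{AvMV15} and for read-$4$ formulae \cite{KS26}. A hitting set shows that few values determine the polynomial, but it gives no efficient way to compute the remaining values.

Worst-case reconstruction algorithms are known for sparse polynomials \cite{KS01}, for read-once oblivious branching programs in a known order \cite{BBB00,KS06}, for depth-$3$ and multilinear depth-$4$ circuits of constant top fan-in \cite{SSV25,BSV20}, for read-once determinants \cite{ACG26} and for several kinds of sums of powers \cite{KST26}. Some of these, like ours, return a representation outside the input class. For general and for multilinear formulae, efficient algorithms were given for \emph{random} inputs \cite{GKL11,GKQ14}.

In the Boolean world, natural proofs give approximate learning algorithms \cite{CIKK16}. In the arithmetic world, \cite{KS19,GKS20} derive learning algorithms from lower bounds under non-degeneracy assumptions. Theorem \ref{THM:natural} is exact and needs no such assumption. A Boolean analogue of Theorem \ref{THM:readk} is unlikely, since read-thrice Boolean formulae are cryptographically hard to learn with membership queries \cite{AK95}.

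Several of our ingredients are borrowed. Counting the parameters of a restricted formula is the idea behind Kalorkoti's lower bound \cite{Kal85}, and obtaining equations from such counts is as in \cite{HS80}. A hybrid argument followed by root lifting \cite{Kal89} is the core of the hardness-to-randomness results of \cite{KI04,GKSS22}. Recent work of Bhat, Dutta, Kaplan, Shpilka and Shringi, described in \cite{KST26}, recovers sums of powers from an annihilating differential operator. The vanishing of the commutator used in \cite{SV14,Vol14} amounts to a cube equation with $m=2$. Our contribution is to turn an arbitrary cube equation into a recurrence on a small family of restrictions.

\subsection{Organization}

Section \ref{sec:prelim} fixes notation and collects standard tools. Section \ref{sec:cube} develops cube equations. Section \ref{sec:main} contains the algorithm and the proofs of Theorems \ref{THM:readk} and \ref{THM:size}. Section \ref{sec:apps} derives Theorems \ref{THM:det}, \ref{THM:ml} and \ref{THM:natural} and the first part of Theorem \ref{THM:local}. The negative results and some open questions are in Section \ref{sec:lower}.

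\section{Preliminaries}
\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$ and assume $n\geq2$. Degree bounds are at least $1$, logarithms are in base $2$ and derivatives are formal. Circuits and formulae have gates $+$ and $\times$ of fan-in two, and their inputs are variables or field elements.

For $n$-tuples $\ub,\vb$ and $I\subseteq[n]$, let $\hyb{\ub}{\vb}{I}$ be the tuple that agrees with $\vb$ on $I$ and with $\ub$ elsewhere. The \emph{restriction of $P$ to $I$ at $\ab$} is
\[
P_I(\xb)\eqdef P(\hyb{\ab}{\xb}{I}).
\]
The assignment $\ab$ will be clear from the context. A statement holds at a \emph{typical} assignment if it holds for all $\ab\in\overline{\F}^n$ outside the zero set of some non-zero polynomial.

Random elements are drawn from a finite set $V\subseteq\F$ whose size is a sufficiently large polynomial in the running time. If $\F$ is too small, we work in an extension whose degree $t$ is logarithmic in the running time. A circuit over this extension that computes a polynomial over $\F$ becomes a circuit over $\F$, larger by a factor of $\poly(t)$, by writing each gate in a basis.

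\subsection{Some Useful Facts about Polynomials}

\begin{lemma}[\cite{Zip79,Sch80}]
\label{lem:sz}
A non-zero polynomial of degree at most $d$ vanishes at a random point with coordinates in $V$ with probability at most $d/|V|$.
\end{lemma}

For $\bb\in\F^n$, let $\mb$ be the ideal generated by $x_1-b_1,\ldots,x_n-b_n$. The \emph{$d$-truncation of $f$ at $\bb$} is the unique polynomial of degree at most $d$ that is congruent to $f$ modulo $\mb^{d+1}$. The next fact follows by homogenization \cite{Str73} and by interpolation, respectively.

\begin{fact}
\label{fact:ops}
Let $f\in\Fn$ be given by a circuit of size $\sigma$. A circuit for its $d$-truncation at $\bb$ can be built in time $\poly(n,\sigma,d)$, regardless of the degree of $f$. If $\deg f\leq D$, then circuits for all the derivatives $\partial^ef/\partial x_i^e$ can be built in time $\poly(n,\sigma,D)$.
\end{fact}

We use Newton iteration in the following form.

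\begin{lemma}
\label{lem:lift}
Let $R\in\F[y_0,\ldots,y_t]$ and $f,g_1,\ldots,g_t\in\Fn$ satisfy $R(f,g_1,\ldots,g_t)\equiv0$. Suppose that
\[
c\eqdef\frac{\partial R}{\partial y_0}\bigl(f(\bb),g_1(\bb),\ldots,g_t(\bb)\bigr)\neq0,
\]
and that $\tilde g_j-g_j\in\mb^{d+1}$ for all $j$. Define $f_0=f(\bb)$ and $f_{e+1}=f_e-c^{-1}R(f_e,\tilde g_1,\ldots,\tilde g_t)$. Then $f_d-f\in\mb^{d+1}$.
\end{lemma}

\begin{proof}
We show that $\delta_e\eqdef f_e-f$ lies in $\mb^{e+1}$ for $e\leq d$. This is clear for $e=0$. If it holds for some $e<d$, then modulo $\mb^{e+2}$ we have
\[
R(f_e,\tilde g_1,\ldots,\tilde g_t)=R(f+\delta_e,g_1,\ldots,g_t)=\delta_e\cdot\frac{\partial R}{\partial y_0}(f,g_1,\ldots,g_t)=c\,\delta_e.
\]
Hence $\delta_{e+1}\in\mb^{e+2}$.
\end{proof}

The last tool is a dimension count.

\begin{lemma}
\label{lem:count}
Let $\Gamma_1,\ldots,\Gamma_t$ be $N$-tuples of multilinear polynomials in $p$ variables over $\F$. If $2^N>t(N+1)^p$, then there is a non-zero multilinear $Q\in\F[y_1,\ldots,y_N]$ with $Q(\Gamma_i)\equiv0$ for all $i$. Given the tuples, it can be found in time $2^{\BigO(N)}$.
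\end{lemma}

\begin{proof}
Regard the $2^N$ coefficients of $Q$ as unknowns. Each $Q(\Gamma_i)$ has individual degrees at most $N$, and so has at most $(N+1)^p$ coefficients. These are linear forms in the unknowns. We obtain a homogeneous linear system with fewer equations than unknowns, which can be written down and solved in time $2^{\BigO(N)}$.
\end{proof}

\subsection{Formulae and Skeletons}

\begin{definition}[Skeleton]
A \emph{skeleton} in $z_1,\ldots,z_m$ is a full binary tree with a variable at each leaf and an operation from $\{+,\times\}$ at each internal node. Each node $\nu$ has two new variables $\alpha_\nu,\beta_\nu$, called \emph{parameters}. It computes $\alpha_\nu\cdot g+\beta_\nu$, where $g$ is its variable if $\nu$ is a leaf, and is the sum or the product of its children otherwise.
\end{definition}

\begin{lemma}
\label{lem:skeleton}
There are at most $(8m)^L$ skeletons in $m$ variables with at most $L$ leaves. Each has at most $4L$ parameters and computes a polynomial that is multilinear in them. If a formula over a field $\K$ has at most $L$ leaves labelled by variables, where $L\geq1$, then its polynomial is obtained from such a skeleton by giving the parameters values in $\K$.
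\end{lemma}

\begin{proof}
There are at most $4^{\ell-1}2^{\ell-1}m^\ell$ skeletons with $\ell$ leaves, and each has $2\ell-1$ nodes. Multilinearity holds because each parameter is used once. For the last claim, replace every variable-free subformula by its value. A gate with one constant input applies an affine map to its other input, and this map can be absorbed into the parameters of that input. A constant polynomial is obtained from a single leaf with $\alpha=0$.
\end{proof}

\section{Cube Equations}
\label{sec:cube}

Throughout, $\ub$ and $\vb$ are $n$-tuples of new variables. Given $S\subseteq[n]$ of size $m$, we identify $S$ with $[m]$ in increasing order, so that the variables $y_U$ for $U\subseteq[m]$ are also indexed by the subsets of $S$.

\begin{definition}[Cube Equation]
The \emph{table} of $P\in\Fn$ on $S$ is the tuple of polynomials
\[
\Tab_S(P)\eqdef\bigl(P(\hyb{\ub}{\vb}{U})\bigr)_{U\subseteq S}.
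\]
A non-zero $Q\in\F[y_U:U\subseteq[m]]$ is a \emph{cube equation for $P$ on $S$} if $Q(\Tab_S(P))\equiv0$. It is \emph{regular} if in addition $\frac{\partial Q}{\partial y_\emptyset}(\Tab_S(P))\not\equiv0$.
\end{definition}

For example, if $P=g\cdot h$ where $g$ does not depend on $x_2$ and $h$ does not depend on $x_1$, then $y_\emptyset y_{\{1,2\}}-y_{\{1\}}y_{\{2\}}$ is a cube equation for $P$ on $\{1,2\}$.

Call a polynomial \emph{admissible} if the characteristic of $\F$ is $0$ or exceeds all of its individual degrees. Multilinear polynomials are admissible over every field. We first show that an admissible cube equation can be made regular.

\begin{lemma}
\label{lem:regular}
Let $\deg P\leq d$, and let $Q$ be an admissible cube equation for $P$ on $S$, of degree at most $D$ and given by a circuit of size $\sigma$. With non-adaptive oracle access to $P$, a circuit for a regular cube equation for $P$ on $S$ can be found in time $\poly(n,2^m,\sigma,D)$, with error probability at most $\poly(2^m,d,D)/|V|$.
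\end{lemma}

\begin{proof}
Number the subsets of $S$ from $1$ to $N=2^m$, and write the variables as $y_1,\ldots,y_N$ and the table as $(J_1,\ldots,J_N)$. The polynomial
\[
Q(J_1,\ldots,J_j,y_{j+1},\ldots,y_N)
\]
is non-zero for $j=0$ and zero for $j=N$. Let $j$ be the first index for which it is zero. Substitute random constants for $y_{j+1},\ldots,y_N$ in $Q$, and call the result $Q'(y_1,\ldots,y_j)$. Except with probability $dD/|V|$, the polynomial
\[
q(y)\eqdef Q'(J_1,\ldots,J_{j-1},y)\in\F[\ub,\vb][y]
\]
is non-zero. It has $J_j$ as a root, so $q=(y-J_j)^\mu\tilde q$ with $\mu\geq1$ and $\tilde q(J_j)\not\equiv0$. Since $\mu\leq\deg_{y_j}Q$, admissibility gives $\mu!\neq0$ in $\F$. Thus $q^{(e)}(J_j)\equiv0$ for $e<\mu$, while $q^{(\mu)}(J_j)=\mu!\,\tilde q(J_j)\not\equiv0$. Put $R'\eqdef\partial^{\mu-1}Q'/\partial y_j^{\mu-1}$, and let $W\subseteq S$ be the $j$-th subset. We have shown that
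\begin{equation}
\label{eq:pivot}
R'(\Tab_S(P))\equiv0\qquad\text{and}\qquad\frac{\partial R'}{\partial y_W}(\Tab_S(P))\not\equiv0.
\end{equation}

It remains to move $W$ to $\emptyset$. Exchanging $u_i$ and $v_i$ for every $i\in W$ is an automorphism of $\F[\ub,\vb]$. It maps the entry of the table indexed by $U$ to the entry indexed by the symmetric difference $U\triangle W$. Let $R$ be obtained from $R'$ by replacing each $y_U$ with $y_{U\triangle W}$. Applying the automorphism to \eqref{eq:pivot} shows that $R$ is a regular cube equation.

Finding $j$ and $\mu$ takes at most $N+D$ identity tests on polynomials of degree at most $dD$. By Lemma \ref{lem:sz}, each test can be done by querying the table at a fresh random point. Fact \ref{fact:ops} provides the circuits for the derivatives.
\end{proof}

A regular cube equation on $S$ is a recurrence for every restriction of $P$ in which $S$ is alive.

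\begin{lemma}
\label{lem:recurrence}
Let $\deg P\leq d$, let $R$ be a regular cube equation for $P$ on $S$ of degree at most $D$, and let $S\subseteq I\subseteq[n]$. Then the restrictions of $P$ at any $\ab$ satisfy
\[
R\bigl((P_{I\setminus U})_{U\subseteq S}\bigr)\equiv0.
\]
Moreover, for independent random $\ab,\bb\in V^n$, except with probability $dD/|V|$,
\[
\frac{\partial R}{\partial y_\emptyset}\bigl((P_{I\setminus U}(\bb))_{U\subseteq S}\bigr)\neq0.
\]
\end{lemma}

\begin{proof}
Substitute $\ub=\hyb{\ab}{\xb}{I}$ and $\vb=\ab$. Then $\hyb{\ub}{\vb}{U}$ becomes $\hyb{\ab}{\xb}{I\setminus U}$, which proves the first claim.

For the second, let $\rho\eqdef\frac{\partial R}{\partial y_\emptyset}(\Tab_S(P))$. This is a non-zero polynomial of degree at most $dD$ in $u_1,\ldots,u_n$ and the $v_i$ with $i\in S$. We evaluate it at $u_i=b_i$ for $i\in I$, at $u_i=a_i$ for $i\notin I$, and at $v_i=a_i$ for $i\in S$. As $S\subseteq I$, no coordinate of $\ab$ is used twice. The values are therefore independent and uniform, and Lemma \ref{lem:sz} applies.
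\end{proof}

We now construct one equation that works for all read-$k$ formulae. Let $\mathbf 1_U\in\{0,1\}^m$ be the indicator vector of $U$. For $k\geq2$, let $m(k)$ be the least positive integer $m$ with $2^m>km(5m+6)$. Then $m(k)=\BigO(\log k)$ and $2^{m(k)}=\BigO(k\log^2k)$.

\begin{proposition}
\label{prop:Qk}
Let $m=m(k)$. In time $2^{\BigO(k\log^2k)}$ one can construct a non-zero multilinear polynomial $Q_k$ over $\F$ with the following properties.
\begin{enumerate}
\item If $g(z_1,\ldots,z_m)$ has a read-$k$ formula over an extension of $\F$, then $Q_k\bigl((g(\mathbf 1_U))_{U\subseteq[m]}\bigr)=0$.
\item If $|S|=m$ and $P$ has a formula that reads each variable of $S$ at most $k$ times, then $Q_k$ is a cube equation for $P$ on $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N=2^m$. For each skeleton in $z_1,\ldots,z_m$ with at most $km$ leaves, consider its $N$ values on $\{0,1\}^m$. By Lemma \ref{lem:skeleton}, we get $t\leq(8m)^{km}$ tuples of multilinear polynomials in $p=4km$ parameters. Since
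\[
\log t+p\log(N+1)\leq km(m+2)+4km(m+1)=km(5m+6)<N,
\]
Lemma \ref{lem:count} gives a non-zero multilinear $Q_k$ that vanishes identically on all of them. These identities remain true when the parameters take values in any extension of $\F$. This proves the first property.

For the second, substitute $x_i=u_i+(v_i-u_i)z_i$ for $i\in S$ and $x_i=u_i$ for $i\notin S$. The result is a read-$k$ formula $g(\zb)$ over the field $\F(\ub,\vb)$, and $g(\mathbf 1_U)=P(\hyb{\ub}{\vb}{U})$.
\end{proof}

\section{Main}
\label{sec:main}

We now show that cube equations suffice for reconstruction. We allow a set $H$ of exceptional variables about which nothing is assumed. It will be empty except in the proof of Theorem \ref{THM:size}.

\begin{theorem}[Main]
\label{thm:main}
Let $P\in\Fn$ have degree at most $d$, let $H\subseteq[n]$ and let $m\geq1$. Let $\Qs$ be a list of circuits, of total size $\sigma$, that compute non-zero admissible polynomials of degree at most $D$. Suppose that for every $S\subseteq[n]\setminus H$ of size $m$, some member of $\Qs$ is a cube equation for $P$ on $S$. Then Algorithm \ref{alg:main} reconstructs $P$, with non-adaptive queries, in time
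\[
\poly\bigl(n^m,\ (d+1)^{m+|H|},\ \sigma,\ D\bigr).
\]
\end{theorem}

After renaming the variables we may assume that $H=[h]$. The algorithm builds a single circuit, in which certain gates are named $C_I$. When writing the arguments of $R_S$ we put $y_\emptyset$ first.

\begin{algorithm}[ht]
\KwIn{$n,d,m,h,D,\Qs$ and oracle access to $P$.}
\KwOut{A circuit for $P$.}
\ForEach{$S\subseteq[n]\setminus[h]$ of size $m$}{
Find a cube equation for $P$ on $S$ in $\Qs$ by random evaluation (abort if there is none)\;
Turn it into a regular cube equation $R_S$ using Lemma \ref{lem:regular}\;
}
Pick $\ab,\bb\in V^n$ at random (all restrictions below are at $\ab$)\;
\ForEach{$T\subseteq[n]\setminus[h]$ of size less than $m$}{
Interpolate $P_{[h]\cup T}$, and add a subcircuit with output gate $C_{[h]\cup T}$ that computes it\;
}
\For{$i=h+1,\ldots,n$}{
\ForEach{$T\subseteq[n]\setminus[i]$ of size $m-1$}{
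Set $S=T\cup\{i\}$ and $I=[i]\cup T$\;
Compute $c=\frac{\partial R_S}{\partial y_\emptyset}\bigl((P_{I\setminus U}(\bb))_{U\subseteq S}\bigr)$ using the oracle (abort if $c=0$)\;
Let $f_0$ be the constant $P_I(\bb)$\;
\For{$e=0,\ldots,d-1$}{
Add gates computing $f_{e+1}=f_e-c^{-1}R_S\bigl(f_e,(C_{I\setminus U})_{\emptyset\neq U\subseteq S}\bigr)$\;
}
Let $C_I$ be the gate $f_d$\;
}
}
Output a circuit for the $d$-truncation of $C_{[n]}$ at $\bb$\;
\caption{Reconstruction from Cube Equations}
\label{alg:main}
\end{algorithm}

\begin{proof}
There are at most $n^m$ sets $S$ and at most $n^m$ pairs $(i,T)$. By Lemmas \ref{lem:sz}, \ref{lem:regular} and \ref{lem:recurrence} and a union bound, with probability at least $9/10$ every $R_S$ is a regular cube equation and every $c$ is non-zero. Assume that this is so. We prove the following by induction on $i=h,\ldots,n$.
\begin{quote}
At the end of round $i$, for every $T\subseteq[n]\setminus[i]$ with $|T|<m$, the gate $C_{[i]\cup T}$ exists and is congruent to $P_{[i]\cup T}$ modulo $\mb^{d+1}$.
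\end{quote}
Here round $h$ means the interpolation step, for which the claim is clear. Let $i>h$, and put $S=T\cup\{i\}$ and $I=[i]\cup T=[i-1]\cup S$.

\medskip\noindent
\textbf{Case $1$:} $|T|<m-1$. Then $|S|<m$, so $C_I$ is already provided by the claim for $i-1$.

\medskip\noindent
\textbf{Case $2$:} $|T|=m-1$. For every non-empty $U\subseteq S$ we have
\[
I\setminus U=[i-1]\cup(S\setminus U)\qquad\text{and}\qquad|S\setminus U|<m.
\]
By the claim for $i-1$, the gate $C_{I\setminus U}$ exists and is congruent to $P_{I\setminus U}$. By Lemma \ref{lem:recurrence} we have $R_S\bigl(P_I,(P_{I\setminus U})_{U\neq\emptyset}\bigr)\equiv0$. As $c\neq0$, Lemma \ref{lem:lift} shows that $C_I=f_d$ is congruent to $P_I$.

\medskip
For $i=n$ and $T=\emptyset$ we get that $C_{[n]}$ is congruent to $P$. Since $\deg P\leq d$, the $d$-truncation of $C_{[n]}$ is exactly $P$.

We turn to the running time. The algorithm interpolates at most $n^m$ polynomials, each in fewer than $h+m$ variables, on grids of side $d+1$. Each pair $(i,T)$ adds $d$ copies of the circuit for $R_S$ and $\BigO(d)$ further gates. Earlier gates are reused and never copied, so these costs add up. The truncation is performed once, using Fact \ref{fact:ops}. Finally, all the query points are determined by the random choices alone.
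\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:readk}]
A read-$k$ formula has degree at most $d=kn$. By Proposition \ref{prop:Qk}, we may apply Theorem \ref{thm:main} with $H=\emptyset$, $m=m(k)$ and $\Qs=\{Q_k\}$. The polynomial $Q_k$ is multilinear, and hence admissible over every field. Here $D\leq2^m$ and $\sigma=2^{\BigO(k\log^2k)}$, so the time is
\[
2^{\BigO(k\log^2k)}\cdot(kn)^{\BigO(\log k)}=2^{\BigO(k\log^2k)}\cdot n^{\BigO(\log k)}.\qedhere
\]
\end{proof}

This algorithm never evaluates the circuit that it builds. Its numbers come from Gaussian elimination, from interpolation, and from evaluating $Q_k$ and its derivatives. Over $\mathbb Q$, its bit complexity is therefore polynomial in the above bound and in the length of the oracle's answers.

\begin{proof}[Proof of Theorem \ref{THM:size}]
The degree of $P$ is at most $s$. By testing whether $P\equiv P|_{x_i=0}$ for each $i$, we find the variables on which $P$ depends, and we set the others to $0$. So we may assume that $n\leq s$.

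Let $k=\lceil\sqrt{s/\log s}\,\rceil+1$. Fix a formula of size at most $s$ for $P$, and let $H$ be the set of variables that it reads more than $k$ times. Then $|H|\leq s/k$. By Proposition \ref{prop:Qk}, $Q_k$ is a cube equation for $P$ on every set of size $m(k)$ that avoids $H$. Given $H$, Theorem \ref{thm:main} therefore reconstructs $P$ in time
\[
2^{\BigO(k\log^2k)}\cdot s^{\BigO(s/k+\log k)}=2^{\BigO(\sqrt s\,\log^{3/2}s)}.
\]
We do not know $H$, so we run the algorithm on each of the at most $(s+1)^{s/k}$ candidates, discarding runs in which a step fails. Every output computes a polynomial of degree at most $s$, because it is a truncation. We compare each output with the oracle at a fresh random point and return one that agrees. By Lemma \ref{lem:sz}, with high probability no incorrect circuit passes this test.
\end{proof}

\section{Applications}
\label{sec:apps}

To reconstruct another class, it is enough to supply its cube equations.

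\subsection{Read-$k$ Determinants}

\begin{proof}[Proof of Theorem \ref{THM:det}]
Let $m$ be the least positive integer with $2^m>(k^2m^2+1)(m+1)$. Then $m=\BigO(\log k)$ and $2^m=\BigO(k^2\log^3k)$. Let $\gamma$ be a variable and let $B$ be a $km\times km$ matrix of variables, viewed as an $m\times m$ array of $k\times k$ blocks. For $U\subseteq[m]$, let $B_U$ consist of the blocks with both indices in $U$, and put $\det B_\emptyset=1$. The tuple $(\gamma\det B_U)_U$ is multilinear in $k^2m^2+1$ variables. By Lemma \ref{lem:count}, in time $2^{\BigO(2^m)}$ we find a non-zero multilinear $Q$ that vanishes on it.

We claim that $Q$ is a cube equation for $P=\det(A_0+\sum_ix_iA_i)$ on every $S$ of size $m$. If $P\equiv0$, take $\gamma=0$. Otherwise $M=A_0+\sum_iu_iA_i$ is invertible over $\F(\ub,\vb)$. For $i\in S$ write $(v_i-u_i)A_i=X_iY_i$, where $X_i$ has $k$ columns and $Y_i$ has $k$ rows. The identity $\det(\mathrm{Id}+XY)=\det(\mathrm{Id}+YX)$ gives
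\[
P(\hyb{\ub}{\vb}{U})=\det\Bigl(M+\sum_{i\in U}X_iY_i\Bigr)=\det M\cdot\det\Bigl(\mathrm{Id}+(Y_iM^{-1}X_j)_{i,j\in U}\Bigr).
\]
So $\Tab_S(P)$ is the value of our tuple at $\gamma=\det M$ and $B=\mathrm{Id}+(Y_iM^{-1}X_j)_{i,j\in S}$, which proves the claim. The rank bound implies $\deg P\leq kn$, and Theorem \ref{thm:main} completes the proof.
\end{proof}

\subsection{Multilinear Formulae}

Let $g$ be a multilinear polynomial in an even number $m$ of variables, and let $(A,B)$ be a partition of the variables into two halves. The \emph{coefficient matrix} of $g$ has a row for each $U\subseteq A$ and a column for each $W\subseteq B$. Its entry is the coefficient of $\prod_{i\in U\cup W}x_i$ in $g$. We say that $g$ has \emph{full rank} if this matrix is non-singular for every such partition. We use Raz's lower bound.

\begin{lemma}[\cite{Raz09,Raz06}]
\label{lem:raz}
There is an absolute constant $c>0$ such that, for all large even $m$ and over every field, any multilinear formula for an $m$-variate polynomial of full rank has size at least $m^{c\log m}$.
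\end{lemma}

\begin{proof}[Proof of Theorem \ref{THM:ml}]
As in the proof of Theorem \ref{THM:size}, we may assume that $n\leq s$. Choose a large even $m=2^{\BigO(\sqrt{\log s})}$ with $m^{c\log m}>s$. Let $\Qs$ consist of the polynomials
\[
\det\,(y_{U\cup W})_{U\subseteq A,\,W\subseteq B},
\]
one for each partition $(A,B)$ of $[m]$ into halves. The entries of each matrix are distinct variables, so these polynomials are non-zero and multilinear. They have circuits of total size $2^{\BigO(m)}$ \cite{Ber84}.

Fix $S$ of size $m$ and substitute $x_i=u_i$ for $i\notin S$. This gives a multilinear formula of size at most $s$ over $\F(\ub,\vb)$ in the variables of $S$. By Lemma \ref{lem:raz}, its coefficient matrix $M$ is singular for some partition $(A,B)$ of $S$. Now
\[
\bigl(P(\hyb{\ub}{\vb}{U\cup W})\bigr)_{U\subseteq A,\,W\subseteq B}=E_A\,M\,E_B^{\top},
\]
where row $U$ of $E_A$ lists the values at $\hyb{\ub}{\vb}{U}$ of the multilinear monomials in $A$, and $E_B$ is defined likewise. The left side is thus singular, so $\Qs$ contains a cube equation for $P$ on $S$. Theorem \ref{thm:main}, with $d=n$, gives time $s^{\BigO(m)}=2^{2^{\BigO(\sqrt{\log s})}}$.
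\end{proof}

\subsection{Natural Proofs}

\begin{proof}[Proof of Theorem \ref{THM:natural}]
The coefficients of an $m$-variate multilinear polynomial are obtained from its values on $\{0,1\}^m$ by an invertible linear map. Composing the given polynomial with this map gives a non-zero $Q$ of degree $D$, with a circuit of size $\sigma+2^{\BigO(m)}$. It vanishes on $(g(\mathbf 1_U))_U$ for every $m$-variate $g\in\mathcal C$.

Let $P\in\mathcal C$, let $|S|=m$, and give $\ub,\vb$ any values in $\F^n$. Substituting $x_i=u_i+(v_i-u_i)z_i$ for $i\in S$ and $x_i=u_i$ for $i\notin S$ yields an $m$-variate member of $\mathcal C$. Hence $Q(\Tab_S(P))$ vanishes on all of $\F^{2n}$. As $\F$ is infinite, $Q$ is a cube equation for $P$ on $S$. Apply Theorem \ref{thm:main} with $d=n$.
\end{proof}

\subsection{From Local Formulae to Global Circuits}

\begin{proof}[Proof of Theorem \ref{THM:local}, part 1]
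Take $m=m(k)$ and let $|S|=m$. For a typical $\ab$ the restriction $P_S$ has a read-$k$ formula. It remains read-$k$ under the substitution $x_i=a_i+(v_i-a_i)z_i$ for $i\in S$. By the first part of Proposition \ref{prop:Qk}, the polynomial $Q_k(\Tab_S(P))$ vanishes whenever $\ub$ is typical, and so it vanishes identically. A typical restriction preserves the degree of each live variable, so the individual degrees of $P$ are at most $k$. The proof of Theorem \ref{THM:readk} now applies to $P$ unchanged and produces the required circuit.
\end{proof}

\section{Lower Bounds \& Discussion}
\label{sec:lower}

Our positive results all conclude with a circuit. This section gives two obstacles to asking for more.

\subsection{No Local Characterization of Read-$k$ Formulae}

\begin{proof}[Proof of Theorem \ref{THM:local}, part 2]
There is a graph $([n],E)$ with $N=\Omega(n^{1+1/\ell})$ edges and no cycle of length at most $\ell$. This is the argument of Erd\H{o}s \cite{Erd59}: a random graph with edge probability $n^{1/\ell-1}$ has at most $\ell n$ such cycles in expectation, and we delete an edge from each.

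Let $L=\lfloor N/(10\log n)\rfloor$. For each skeleton in $x_1,\ldots,x_n$ with at most $L$ leaves, consider the coefficients of the $N$ monomials $x_ix_j$ with $\{i,j\}\in E$. They are multilinear in the parameters, and $(8n)^L(N+1)^{4L}<2^N$ for large $n$. By Lemmas \ref{lem:count} and \ref{lem:skeleton}, some non-zero multilinear $Q$ vanishes on these coefficients for every formula with at most $L$ variable leaves. A non-zero multilinear polynomial is non-zero somewhere on $\{0,1\}^N$. Hence there is $E'\subseteq E$ such that every formula for
\[
P\eqdef\sum_{\{i,j\}\in E'}x_ix_j
\]
has more than $L$ variable leaves. Some variable is then read more than $L/n=\Omega(n^{1/\ell}/\log n)$ times.

Now let $|S|=\ell$. The edges of $E'$ inside $S$ form a forest. Choose a root in each of its trees. At any assignment there are constants $c$ and $c_i$ such that
\[
P_S=c+\sum_{i\in S}x_i\Bigl(c_i+\sum_{j\text{ a child of }i}x_j\Bigr).
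\]
The summands with $i$ at even depth are variable-disjoint ROPs, and so are those with $i$ at odd depth. Thus $P_S$ is a sum of two ROPs.
\end{proof}

A sum of two ROPs has a multilinear read-$k$ formula for every $k\geq2$. So no value of $\ell oc(k)$ satisfies the conjecture of \cite{Vol14}.

\subsection{Hardness of Finding Read-Once Summands}

Let $f$ be a ROP over a field $\K$ and let $c\in\K$. We call a variable $x$ \emph{$c$-marked in $f$} if there is a variable $w\neq x$ such that $\partial f/\partial w$ is non-zero but vanishes at $x=c$. A \emph{$c$-operation} on a variable either differentiates with respect to it or sets it to an element of $\K\setminus\{c\}$.

\begin{lemma}
\label{lem:marks}
Let $f\in\K[X]$ be a ROP.
\begin{enumerate}
\item Each variable is $c$-marked in $f$ for at most one $c$.
\item Let $Z\subseteq X$, and suppose that more than $3|Z|+1$ variables of $X$ are not $c$-marked in $f$. Then $f$ can be mapped to $0$ by $c$-operations on at most two distinct variables outside $Z$, one operation on each.
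\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are clear for constant $f$. Otherwise, represent $f$ by a skeleton with distinct leaf labels, parameters in $\K$, and as few leaves as possible. Then every $\alpha_\nu$ is non-zero and every node computes a non-constant polynomial. For a leaf $w$, consider the product gates on the path from $w$ to the root. Up to a non-zero scalar, $\partial f/\partial w$ is the product of their children that lie off the path.

If $x$ is $c$-marked, then one of these factors vanishes at $x=c$, for some $w$. This factor is a node on the path from $x$ to the root. The lowest node on that path that vanishes at $x=c$ must be the leaf $x$ itself. Indeed, the sum or product of a non-zero polynomial and a non-constant polynomial in other variables is non-constant. So $c$ is the unique root of the affine function computed at the leaf $x$, which proves the first claim.

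For the second claim, if $f$ does not depend on some variable outside $Z$, we differentiate with respect to it. Otherwise all the variables outside $Z$ are leaves, and there are at least two of them. For a leaf $x$, let $w(x)$ be the leaf in the subtree of its sibling that is next to $x$ in the left-to-right order. Each leaf equals $w(x)$ for at most two leaves $x$. Hence there is an $x$ that is not $c$-marked and for which both $x$ and $w=w(x)$ lie outside $Z$. If the parent of $x$ is a sum gate, then $\partial^2f/\partial x\,\partial w\equiv0$. If it is a product gate, then the non-zero polynomial $\partial f/\partial w$ vanishes at $x=c'$, where $c'$ is the root of the affine function at the leaf $x$. As $x$ is not $c$-marked, $c'\neq c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:hard}]
We reduce from $k$-colorability. Let $G$ be a graph on $[r]$ with no isolated vertex, and put $t=r+2k$. Give each edge $e$ its own set $X_e$ of $6t+3$ variables. For $i\in[r]$ define
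\[
X_i\eqdef\bigcup_{e\ni i}X_e,\qquad h_i\eqdef\prod_{x\in X_i}(x-i),\qquad\text{and let}\qquad P_G\eqdef\sum_{i\in[r]}h_i.
\]
This is a multilinear read-twice formula. If $G$ is $k$-colorable, then the $h_i$ in each color class are variable-disjoint, so $P_G$ is a sum of $k$ ROPs.

Conversely, suppose that $P_G=f_1+\cdots+f_k$ for ROPs $f_j$. Fix $i$, and view all the polynomials in $\K[X_i]$, where $\K$ is the field of rational functions in the remaining variables. The $f_j$ are still ROPs. We claim that for some $j=j(i)$, all but at most $3t+1$ variables of $X_i$ are $i$-marked in $f_j$.

Assume otherwise. We choose $i$-operations on distinct variables of $X_i$ as follows.
\begin{itemize}
\item For each neighbor $i'$ of $i$, set one variable of $X_{\{i,i'\}}$ to $i'$. This maps $h_{i'}$ to $0$.
\item Differentiate with respect to one more variable. This maps $h_{i'}$ to $0$ for every non-neighbor $i'\neq i$, since $h_{i'}\in\K$.
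\item For $j=1,\ldots,k$, use Lemma \ref{lem:marks} to choose at most two further operations that map $f_j$ to $0$. Here $Z$ is the set of variables used so far, and $|Z|\leq t$.
\end{itemize}
These operations are $\K$-linear and commute. Their composition therefore maps $\sum_jf_j-\sum_{i'\neq i}h_{i'}=h_i$ to $0$. But each of them only replaces one factor $x-i$ of $h_i$ by a non-zero element of $\K$. This contradiction proves the claim.

A variable that is $i$-marked over $\K$ is also $i$-marked in the original polynomial over $\mathbb Q$. Suppose that $j(i)=j(i')$ for an edge $e=\{i,i'\}$. As $|X_e|>2(3t+1)$, some variable of $X_e$ is both $i$-marked and $i'$-marked in the same ROP, contradicting Lemma \ref{lem:marks}. Hence $i\mapsto j(i)$ is a proper $k$-coloring.

For the last assertion of the theorem, run the supposed algorithm on $P_G$ for its allotted time. Accept if it returns a sum of $k$ read-once formulae that passes a randomized identity test against $P_G$.
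\end{proof}

\subsection{Open Questions}

Can read-$k$ formulae be reconstructed in time $g(k)\cdot\poly(n)$ for some function $g$? Smaller cubes alone will not achieve this. Every multilinear polynomial in $\lfloor\log k\rfloor$ variables is read-$k$, so no equation on cubes of that dimension holds for the whole class. It would also be interesting to have a deterministic polynomial-time algorithm for each fixed $k$.

Theorem \ref{THM:hard} leaves room for outputs that are more structured than a circuit. We do not know whether, given oracle access to a read-$k$ formula, one can efficiently find a read-$k$ formula for it, a read-$g(k)$ formula, or even a formula of polynomial size.

Finally, any progress on cube equations improves the algorithms. Suppose that for some $\varepsilon>0$ and $m=s^{1/2-\varepsilon}$ one can construct, in time $2^{\BigO(m)}$, a circuit for a non-zero multilinear polynomial that vanishes on the values on $\{0,1\}^m$ of all formulae of size $\BigO(s)$. Then Theorem \ref{thm:main} breaks the square root in Theorem \ref{THM:size}. Do such equations exist?

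\end{document}
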